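\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\oO{\overline{\Omega}}
\def\uU{\underline{U}}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{Asymptotic uniqueness of the invasion for reaction diffusion equations in arbitrary heterogeneous cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with the solutions of
$$\partial_t u=\operatorname{div}(A(x)\nabla u)+q(x)\cdot\nabla u+f(x,u),$$
on the line or in a cylinder, which start from compactly supported data and converge locally to a stable state. The coefficients are not assumed to be periodic, ergodic or recurrent, and $f$ need not be of the KPP type. In such media there may be no spreading speed and no transition front, and the width of the interface may grow linearly. We prove that the invasion is nevertheless unique: in each end of the cylinder, any two such solutions converge uniformly to each other, up to a constant shift in time. We only require that each point goes through the transition in a bounded time. This holds for all monostable reactions in incompressible flows with zero flux, and for bistable reactions whose intermediate states are unstable. The proof relies on a backward Harnack inequality at the points where one solution lags behind another, and on a path crossing argument which takes the place of the zero number.
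\end{abstract}

\section{Introduction}

\subsection{Hypotheses}

Let $\Omega=\R\times\omega$, where $\omega\subset\R^{N-1}$ is a smooth, bounded and connected open set. The case $N=1$, $\Omega=\R$ is included. We write $x=(x_1,x')$ and $\Omega_R=(-R,R)\times\omega$, and we study
\begin{equation}\label{eq:RD}
\left\{\begin{array}{ll}
\partial_t u=\cL u+f(x,u)&\hbox{in }(0,+\infty)\times\Omega,\\[2pt]
\nu\cdot A\nabla u=0&\hbox{on }(0,+\infty)\times\partial\Omega,
\end{array}\right.
\end{equation}
where $\cL u:=\operatorname{div}(A(x)\nabla u)+q(x)\cdot\nabla u$ and $\nu$ is the outward normal. The matrix $A$ is symmetric and uniformly elliptic. For some $\alpha\in(0,1)$, we assume that $A\in C^{1,\alpha}(\oO)$, $q\in C^\alpha(\oO)$ and $f,f_u\in C^\alpha(\oO\times[0,1])$, with finite global norms, and that
\begin{equation}\label{hyp:f}
f(x,0)=f(x,1)=0\ \hbox{ for all }x,\qquad \sup_{x}f_u(x,1)<0.
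\end{equation}
These hypotheses hold throughout the paper. They say nothing about the stability of $0$, which may change from one region to another.

We call $u$ a {\em localized solution} if it solves (\ref{eq:RD}) with a continuous, compactly supported initial datum with values in $[0,1]$. It is an {\em invading solution} if, moreover, $u(t,\cdot)\to1$ locally uniformly as $t\to+\infty$. An invading solution has {\em bounded duration} if
\begin{equation}\label{hyp:BD}
\sup_{x\in\oO}\big|\{t>0\ :\ \e\le u(t,x)\le1-\e\}\big|<+\infty\quad\hbox{for all }\e\in(0,1/2).
\end{equation}
This bounds the time that a given point spends in the interface. The spatial width of the interface is allowed to be unbounded.

\subsection{The shape of invading solutions and earlier works}

In a homogeneous medium, invading solutions approach a traveling front. This goes back to Kolmogorov, Petrovskii and Piskunov \cite{KPP}. By the results of Fife and McLeod \cite{FM} for bistable reactions and of Bramson \cite{Br} for KPP reactions, the initial datum only leaves its trace through a constant shift in each direction. Convergence to fronts has been studied in cylinders which are invariant along their axis by Roquejoffre \cite{Ro}, and in one-dimensional periodic media in \cite{DGM,Gi,HNRR}.

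In general media, traveling fronts are replaced by the transition fronts of Berestycki and Hamel \cite{BH}, which are entire solutions whose interface has bounded width. For ignition reactions they attract the solutions of the Cauchy problem, up to time shifts. This was proved on the line by Mellet, Nolen, Roquejoffre and Ryzhik \cite{MNRR}, and in cylinders, with periodic $A$ and $q$, by Zlato\v s \cite{Z13}. A class of bistable reactions on the line is treated in \cite{Z17}. These are the results closest to ours. They use the stability of $0$ and the bounded width of the interface.

Both properties are lost for monostable reactions, and most of the classical picture fails with them. Garnier, Giletti and Nadin \cite{GGN} showed that, in slowly varying KPP media, the minimal and maximal spreading speeds $w_*$ and $w^*$ can be different. Nolen, Roquejoffre, Ryzhik and Zlato\v s \cite{NRRZ} found KPP media without any transition front. Hamel and Nadin \cite{HN} proved that the width of the interface can be of order $t$ along a sequence of times. It can also be unbounded in random media \cite{CDS}; see \cite{DHH} for sublinear growth rates. On the positive side, Berestycki and Nadin \cite{BN} estimated the speeds of general KPP equations by generalized principal eigenvalues. Nadin \cite{Na} constructed in every one-dimensional medium a steepest entire solution, called the critical wave.

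These works leave open whether the large time behavior is still dictated by the medium. The speeds $w_*$ and $w^*$ do not depend on the invading solution, but they only describe it at the scale $t$. The aim of this paper is to show that the whole solution is determined by the medium, up to one time shift in each direction and an error $o(1)$.

\section{Statement of the results}

Let us first explain the mechanism. Suppose that $U$ is a solution which increases in time, and write another solution as $v(t,x)=U(t+\tau(t,x),x)$. We want the lag $\tau$ to have a limit along the interface. If it oscillates, the interface contains infinitely many ``early'' points and infinitely many ``late'' points. By the maximum principle, each of them is the end of a space-time path, coming from the distant past, along which $v$ is early or late. Paths that run far behind the interface have little influence, since $1$ is stable. We will deduce that the paths of one kind have to overtake those of the other kind infinitely often. In a cylinder, two paths come within bounded distance when one overtakes the other. Diffusion should then average the two lags, and this cannot happen infinitely many times.

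The difficulty is that these encounters may take place far ahead of the interface, where $U$ is arbitrarily small. There the Harnack inequality averages the lags only if $\partial_tU$ does not grow too fast in time, and this fails far enough ahead. We will show that it does hold wherever $v$ is late.

\subsection{General nonlinearities}

For $\theta\in(0,1)$, define the arrival time $T_u(\theta,x):=\inf\{t\geq0\,:\,u(t,x)\geq\theta\}$.

\begin{thm}\label{th:main}
Assume that (\ref{eq:RD}) has an invading solution with bounded duration. Then all invading solutions have bounded duration. For any two of them, $u$ and $v$, there exist $\tau_+,\tau_-\in\R$ such that
\begin{equation}\label{eq:main}
\sup_{x\in\oO,\ \pm x_1\geq0}\big|v(t,x)-u(t+\tau_\pm,x)\big|\to0\quad\hbox{as }t\to+\infty.
\end{equation}
Moreover, for all $\theta\in(0,1)$,
\begin{equation}\label{eq:arrival}
T_u(\theta,x)-T_v(\theta,x)\to\tau_\pm\quad\hbox{as }x_1\to\pm\infty,\hbox{ uniformly in }x'.
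\end{equation}
\end{thm}

The proof is by contradiction, and it gives no rate of convergence.

\subsection{Monostable and bistable nonlinearities}

We say that the equation is {\em monostable} if
\begin{equation}\label{hyp:mono}
\inf_x f(x,s)>0\quad\hbox{for all }s\in(0,1),
\end{equation}
and if the flow is incompressible with zero flux:
\begin{equation}\label{hyp:q}
\operatorname{div}q=0\hbox{ in }\mathcal{D}'(\Omega),\qquad q\cdot\nu=0\hbox{ on }\partial\Omega,\qquad\int_\omega q_1(x_1,x')\,dx'=0.
\end{equation}
When $N=1$, condition (\ref{hyp:q}) means $q=0$.

\begin{thm}\label{th:mono}
Assume (\ref{hyp:mono}) and (\ref{hyp:q}). Then (\ref{eq:main}) and (\ref{eq:arrival}) hold for any two invading solutions. If in addition $\inf_xf_u(x,0)>0$, they hold for any two nonzero localized solutions.
\end{thm}

To our knowledge, this is the first convergence result which covers monostable equations in arbitrary media. It needs no KPP or concavity condition and no restriction on the size of the heterogeneity.

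A {\em limiting equation} is an equation of the form (\ref{eq:RD}) whose coefficients $(\tilde A,\tilde q,\tilde f)$ are a locally uniform limit of translates of $(A,q,f)$ in the variable $x_1$. A steady state $\phi$ of such an equation is {\em intermediate} if $0<\phi<1$. It is {\em linearly unstable} if, for some $R$, the principal eigenvalue $\lambda$ of
$$\tilde\cL\varphi+\tilde f_u(x,\phi)\varphi=\lambda\varphi\quad\hbox{in }\Omega_R$$
is positive. All problems in $\Omega_R$ are understood with the Dirichlet condition on $x_1=\pm R$ and the conormal condition on $\partial\Omega$.

\begin{thm}\label{th:bist}
Assume that all intermediate steady states of all limiting equations are linearly unstable. Then invading solutions have bounded duration, so that (\ref{eq:main}) and (\ref{eq:arrival}) hold for any two of them.
\end{thm}

This hypothesis is a nonperiodic analogue of the bistability assumption of Fang and Zhao \cite{FZ}. Monostable equations satisfy it because they have no intermediate steady state.

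\subsection{Periodic media}

If the coefficients are $L$-periodic in $x_1$, one can compare a solution with its own translate, as is done for ignition reactions in \cite{Z13}. A {\em pulsating front} with speed $c>0$ is an entire solution $0<\Phi<1$ such that $\Phi(t+L/c,x+Le_1)=\Phi(t,x)$, and which tends locally uniformly to $0$ as $t\to-\infty$ and to $1$ as $t\to+\infty$.

\begin{cor}\label{cor:per}
Assume that the coefficients are $L$-periodic in $x_1$, and let $u$ be an invading solution with bounded duration. Fix $x_0\in\Omega$ and set $t_n:=T_u(1/2,x_0+nLe_1)$. Then there is a smallest positive speed $c^*$ of pulsating fronts, and $t_{n+1}-t_n\to L/c^*$. Every locally uniform limit of a subsequence of $u(t_n+t,x+nLe_1)$ is a pulsating front with speed $c^*$.
\end{cor}

\subsection{Examples}

\noindent{\bf Example 1: slowly varying media.} Let $\partial_tu=\partial_{xx}u+\mu_0(\phi(x))u(1-u)$, where $\mu_0$ is positive, periodic, nonconstant and H\"older continuous, and where $\phi$ is smooth, with $\phi'$ positive and bounded and $\phi(x)=\sqrt{\ln x}$ for large $x$. Then $w_*=2\sqrt{\min\mu_0}<w^*=2\sqrt{\max\mu_0}$ by \cite{GGN}. Theorem \ref{th:mono} shows that all nonzero localized solutions perform the same oscillations between these speeds, with the same profiles and with a lag which tends to a constant.

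\medskip

\noindent{\bf Example 2: pulled and pushed regions in a disordered flow.} In the strip $\R\times(0,1)$, take $q=\nabla^\perp\Psi$, where $\Psi\in C^{1,\alpha}(\oO)$ vanishes on $\partial\Omega$, and
$$f(x,u)=\mu(x)u(1-u)(1+\chi(x)u),$$
where $\mu,\chi\in C^\alpha(\oO)$, $\inf\mu>0$ and $\chi\geq0$. The interface may cross KPP regions and strongly non-KPP regions of arbitrary lengths. Theorem \ref{th:mono} applies to all nonzero localized solutions. If the coefficients are random, it applies to every realization with these properties.

\medskip

\noindent{\bf Example 3: the role of the hypotheses.} Condition (\ref{hyp:BD}) cannot be removed from Theorem \ref{th:main}. A homogeneous tristable equation on the line can produce two stacked fronts with speeds $c_1>c_2>0$ \cite{FM}, and a translation by $h$ shifts them in time by the different amounts $h/c_1$ and $h/c_2$. The cross-section has to be bounded: in $\R^N$, $N\geq2$, the lag between a radial solution and its translate depends on the direction. Some decay of the data is also needed, since KPP fronts exist for a continuum of speeds.

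\bigskip

\noindent{\bf Organization of the paper:} Section \ref{sec:prelim} collects linear estimates and constructs an increasing solution. The backward Harnack inequality is established in Section \ref{sec:back}. Theorem \ref{th:main} is proved in Section \ref{sec:main}, and the other results in Section \ref{sec:appl}.

\section{Preliminary results}\label{sec:prelim}

We extend $f$ to $u\in\R$ as a $C^1$ function of $u$, affine outside $[0,1]$, and we set $\Lambda:=\sup|f_u|$. We fix $\delta\in(0,1/2)$ and $\beta_0>0$ such that $f_u\le-\beta_0$ for $u\geq1-\delta$. Distances $|x-y|$ and balls $B_R(x)$ refer to the geodesic distance in $\oO$. The positive constants $C$ and $c$ may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$. These constants may depend on the solutions under study and on the parameters in each statement, but never on the point $(t,x)$.

\subsection{Linear estimates}

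Let $P_t$ be the semigroup generated by $\cL$ with the conormal condition, and let $k_t(x,y)$ be its kernel. One has $P_t1=1$. We call {\em linear solution} a bounded function $w$ which satisfies the conormal condition and $|\partial_tw-\cL w|\le\Lambda|w|$. Differences of solutions of (\ref{eq:RD}) are linear solutions. So are their time derivatives, away from $t=0$.

We use the following classical facts; see \cite{Ar,Li}. Near $\partial\Omega$, the Gaussian bounds and the Harnack inequality reduce to the interior ones by flattening and reflection.
\begin{itemize}
\item {\em Gaussian bounds.} For all $T>0$ there is $\kappa\geq 1$ such that, for $0<t\le T$,
\begin{equation}\label{eq:gauss}
\kappa^{-1}t^{-N/2}e^{-\kappa|x-y|^2/t}\le k_t(x,y)\le\kappa t^{-N/2}e^{-|x-y|^2/(\kappa t)}.
\end{equation}
By iteration, $P_t{\bf 1}_E(x)\le Ce^{Ct-\operatorname{dist}(x,E)}$ for all $t>0$.
\item {\em Comparison.} A linear solution satisfies
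\begin{equation}\label{eq:comp}
w(s+t)\le e^{\Lambda t}P_t\max(w(s),0),\qquad\hbox{and}\quad w(s+t)\geq e^{-\Lambda t}P_tw(s)\ \hbox{ if }w\geq0.
\end{equation}
\item {\em Harnack inequality.} If $w\geq0$ is a linear solution for times greater than $s-1$, then $w(s,y)\le C(h,R)\,w(t,x)$ whenever $0<h\le t-s\le R$ and $|x-y|\le R$.
\item {\em Gradient estimate.} A linear solution satisfies $|\nabla w(t,x)|\le C\sup_{[t-1,t]\times B_1(x)}|w|$.
\end{itemize}
Localized solutions are classical, and their derivatives $\partial_tu$, $\nabla u$ are bounded for $t\geq1$. They tend to $0$ as $|x_1|\to\infty$, uniformly on bounded time intervals.

\begin{lem}\label{lem:tail}
For all $T,h>0$, one has $\sup_{|x-y|\geq R}k_T(x,y)/k_{T+h}(x,y)\to0$ as $R\to+\infty$. Consequently, every linear solution $w\geq0$ on $[t-T,t+h]$ satisfies
\begin{equation}\label{eq:tail}
\int_{|y-x|\geq R}k_T(x,y)\,w(t-T,y)\,dy\le\e_R\,w(t+h,x),
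\end{equation}
where $\e_R$ only depends on $R$, $T$, $h$ and tends to $0$ as $R\to+\infty$.
\end{lem}
\begin{pf}
Let $\kappa$ correspond to the time $T+h$ in (\ref{eq:gauss}). Choose an integer $n$ such that $s:=T/n<h/\kappa^2$. Then (\ref{eq:gauss}) gives $k_s\le\e'_Rk_{s+h}$ for $|x-y|\geq R/n$, with $\e'_R\to0$. Write $k_T$ as the composition of $n$ kernels $k_s$. If $|x-y|\geq R$, one of the $n$ steps has length at least $R/n$, so that $k_T(x,y)\le n\e_R'k_{T+h}(x,y)$. Inequality (\ref{eq:tail}) then follows from (\ref{eq:comp}).
\end{pf}

A {\em backward path} from $(t,x)$ to time $S\le t$ is the graph of a continuous map $\gamma:[S,t]\to\oO$ with $\gamma(t)=x$. We will use the maximum principle in the following form, which is familiar from zero number theory \cite{Ma}.

\begin{lem}\label{lem:path}
Let $w$ be continuous on $[S,T]\times\oO$ and tend to $0$ as $|x_1|\to\infty$, uniformly in time. Assume that, for $t>S$, it is of class $C^{1,2}$ and satisfies the conormal condition and $\partial_tw-\cL w\le\Lambda|w|$. If $w(T,x)>0$, there is a backward path from $(T,x)$ to time $S$ on which $w>0$.
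\end{lem}
\begin{pf}
The function $z=e^{-(\Lambda+1)t}w$ satisfies $\partial_tz-\cL z<0$ where $z>0$. Let $G$ be the union of the backward paths from $(T,x)$ which lie in $\{z>0\}$. Then $z$ has a positive maximum over $\overline G$, at some point $(t_0,x_0)$. Take a product neighborhood $\mathcal N$ of this point, with connected sections, on which $z>0$. Any path which reaches $\mathcal N$ can be continued to all the earlier points of $\mathcal N$. If $t_0=S$, this proves the lemma. If $t_0>S$, it shows that $\mathcal N\cap\{t\le t_0\}\subset\overline G$. Hence $z$ reaches its maximum over this set at $(t_0,x_0)$. This contradicts the strict differential inequality if $x_0\in\Omega$, and the Hopf lemma if $x_0\in\partial\Omega$.
\end{pf}

\subsection{An increasing solution}

\begin{lem}\label{lem:U}
Let $u$ and $v$ be invading solutions. There exist $H\geq1$ and an invading solution $U$, whose datum satisfies $\max U_0<1$, such that $p:=\partial_tU>0$ for $t>0$ and
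\begin{equation}\label{eq:sandwich}
U(t-H,x)\le u(t,x),\,v(t,x)\le U(t,x)\quad\hbox{for all }t\geq H,\ x\in\oO.
\end{equation}
If one of $u$, $v$, $U$ has bounded duration, so do the other two.
\end{lem}
\begin{pf}
Let the data of $u$ and $v$ be supported in $\{|x_1|<R_0\}$. By the strong maximum principle, $\max(u,v)\le1-c$ on the compact set
$$\Sigma:=\big(\{1\}\times\overline{\Omega_{R_0}}\big)\cup\big([0,1]\times\{|x_1|=R_0\}\big).$$
Let $\hat u$ be a localized solution with datum $g$, where $\max g<1$. Since $1-\hat u(t)\le e^{\Lambda t}P_t(1-g)$, we have $\hat u\geq1-c$ on $\Sigma$ if $g$ is close enough to $1$ on a large enough set. The comparison principle in $[0,1]\times\{|x_1|\geq R_0\}$ then shows that $\hat u\geq\max(u,v)$ everywhere at $t=1$, and thus for $t\geq1$.

In particular $\hat u$ is invading, and for some $T$ one has $\hat u(t)>g$ on the support of $g$ for all $t\in[T,2T]$. The solutions in $\Omega_R$ with datum $g$ increase to $\hat u$ as $R\to+\infty$. For large $R$, such a solution is therefore above $g$ for $t\in[T,2T]$, and by iteration for all $t\geq T$. It follows that the solution in $\Omega_R$ with datum $1$ decreases to a steady state $U_0$ with $g\le U_0<1$. Extend $U_0$ by $0$, and let $U$ be the corresponding solution of (\ref{eq:RD}). Then $U\geq\hat u$ and $U(t)\geq U_0$. Thus $U$ is nondecreasing in time, and $p>0$ by the strong maximum principle. Choosing $H\geq1$ with $u(H),v(H)\geq U_0$ gives (\ref{eq:sandwich}).

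If $\e\le U(\cdot,x)\le1-\e$ on $[t_1,t_2]$, the same holds for $u$ and $v$ on $[t_1+H,t_2]$. Conversely, if $t\geq H$ and $u(t,x)$ or $v(t,x)$ lies in $[\e,1-\e]$, then $U(t,x)\geq\e$ and $U(t-H,x)\le1-\e$. The last claim follows.
\end{pf}

From now until the end of Section \ref{sec:main}, we assume that $U$ has bounded duration.

\begin{lem}\label{lem:behind}
There is $\beta\in(0,\beta_0]$ such that the following holds for all $\e\in(0,1/2)$ and $R>0$.
\begin{enumerate}
\item $p\geq c(\e)$ on $\{t\geq1,\ \e\le U\le1-\e\}$.
\item If $t_0\geq1$ and $U(t_0,x_0)\geq\e$, then
$$p(t,x)+1-U(t,x)\le C(\e,R)\,e^{-2\beta(t-t_0)}\quad\hbox{for all }t\geq t_0,\ x\in B_R(x_0).$$
\end{enumerate}
\end{lem}
\begin{pf}
1. Let $T$ be larger than the supremum in (\ref{hyp:BD}) for $U$ and $\e/4$. Choose $h\in(0,1]$ with $h\sup_{t\geq1}p\le\e/2$. If $t\geq T+2$ and $\e\le U(t,x)\le1-\e$, then $U(t-h,x)\geq\e/2$ and $U(t-h-T,x)\le\e/4$. Hence $p(s,x)\geq\e/(4T)$ for some $s\in[t-h-T,t-h]$, and the Harnack inequality concludes. The remaining points, for which $1\le t\le T+2$, form a compact set.

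2. For some $t_1\in[t_0,t_0+C(\e)]$, one has $U(t_1,x_0)\geq1-\delta/2$. By part 1 and the bound on $\nabla U$, there is $c_0>0$ such that $U$ increases along any curve of speed at most $c_0$, as long as $1-\delta\le U\le1-\delta/2$. Therefore $U(t_1+s,y)\geq1-\delta$ for $|y-x_0|\le c_0s$. Now $z=1-U$ satisfies
$$\partial_tz-\cL z+\beta_0z\le C{\bf 1}_{\{U<1-\delta\}}.$$
For $\theta\in(0,1/2]$, Duhamel's formula on $[t_1+(1-\theta)s,t_1+s]$ gives
$$z(t_1+s,x)\le e^{-\beta_0\theta s}+Ce^{C\theta s+R-c_0s/2}.$$
Taking $\theta$ small, independently of $\e$ and $R$, we get the bound on $1-U$. Lastly, the Harnack inequality gives $p(t,x)\le C\int_{t+1}^{t+2}p(s,x)\,ds\le C(1-U(t,x))$.
\end{pf}

\section{A backward Harnack inequality}\label{sec:back}

We first observe that a bound on the growth of $p$ at a single point controls $p$ from both sides in the past of this point.

\begin{lem}\label{lem:back}
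Let $h,K,R>0$. If $t\geq R+3$ and $p(t+h,x)\le Kp(t,x)$, then $p\asymp p(t,x)$ on $[t-R,t]\times B_R(x)$.
\end{lem}
\begin{pf}
The upper bound is the Harnack inequality. Let $T=R+1$. By (\ref{eq:comp}) and (\ref{eq:tail}),
$$p(t,x)\le e^{\Lambda T}\Big(\sup_{B_{R'}(x)}p(t-T,\cdot)+\e_{R'}Kp(t,x)\Big).$$
For a large fixed $R'$ the last term is absorbed by the left-hand side. The Harnack inequality then gives the lower bound.
\end{pf}

Define the right interface
$$\cT_\e:=\{(t,x)\ :\ t\geq H+1,\ x_1\geq0,\ \e\le U(t,x)\le1-\e\}.$$
Since $p$ is bounded for $t\geq1$, Lemmas \ref{lem:behind} and \ref{lem:back} and the Harnack inequality show that, for all $R$,
\begin{equation}\label{eq:near}
p\asymp1\ \hbox{ on }[t-R,t+R]\times B_R(x)\quad\hbox{if }(t,x)\in\cT_\e\hbox{ and }t\hbox{ is large.}
\end{equation}
The main result of this section is a similar estimate at all the points where $v$ lags behind $U$, however small $U$ is there.

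\begin{prop}\label{prop:late}
Let $a\in(-H,0)$ and $R>H$. If $t$ is large and $v(t,x)\le U(t+a,x)$, then
$$p\asymp p(t+a,x)\quad\hbox{on }[t-R,t+a/2]\times B_R(x).$$
\end{prop}

It follows from the next estimate, whose constant is uniform in time. For a linear equation this would be a consequence of the maximum principle. Here we absorb the nonlinear errors by adding a convex term. If that term is not sufficient at some point, an argument of the second moment type shows that the value at this point comes from a bounded neighborhood, and the Harnack inequality applies.

\begin{lem}\label{lem:key}
Let $\uU(t,x):=U(t-H-1,x)$ and $h\in(0,H)$. There is a constant $C$ such that
$$U(t-h,x)-\uU(t,x)\le C\big(v(t,x)-\uU(t,x)\big)\quad\hbox{for all }t\geq H+1,\ x\in\oO.$$
\end{lem}
\begin{pf}
Set $Y:=U(\cdot-h)-\uU$ and $D:=v-\uU$. These are linear solutions with values in $[0,1]$, and (\ref{eq:sandwich}) gives
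\begin{equation}\label{eq:YD}
Y(t,x)\le\int_{t-H-1}^tp(s,x)\,ds,\qquad D(t,x)\geq\int_{t-H-1}^{t-H}p(s,x)\,ds>0.
\end{equation}

\noindent 1. {\em Bounded times.} As $U_0$ is compactly supported and $v(h)>0$, we have $U_0\le Cv(h)$. By (\ref{eq:comp}), $Y(H+1)\le U(H+1-h)\le Cv(H+1)$. The function $D(H+1)$ is positive and coincides with $v(H+1)$ outside a compact set. Thus $Y\le CD$ at time $H+1$. By (\ref{eq:comp}), an inequality of this form persists during a time $T$, up to a factor $e^{2\Lambda T}$.

Let $T:=H+2$. It is now enough to find $J,K>0$ such that
\begin{equation}\label{eq:ind}
Y(s)+JY(s)^{1+\alpha}\le KD(s)\quad\hbox{for }s=T,2T,3T,\dots
\end{equation}
For any $J$, this holds at $s=T$ if $K$ is large. We assume it at some time $s\geq T$ and prove it at time $s+T$.

\smallskip

\noindent 2. {\em Linearization.} Let $\mathcal S$ be the evolution operator of $\partial_t-\cL-f_u(x,\uU)$ from time $s$ to time $s+T$. Let $\uU+z$ be a solution of (\ref{eq:RD}) with $z(s)\geq0$. By (\ref{eq:comp}) and Jensen's inequality, $z(s+t)^{1+\alpha}\le CP_t(z(s)^{1+\alpha})$ for $0\le t\le T$. Since $f_u$ is H\"older continuous, Duhamel's formula gives
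\begin{equation}\label{eq:lin}
|z(s+T)-\mathcal Sz(s)|\le C_1P_T\big(z(s)^{1+\alpha}\big),
\end{equation}
where $C_1$ only depends on $f$ and $T$. We fix $J:=e^{\Lambda T}(C_1+2)$.

Set $g:=Y(s)$ and $Q:=P_T(g^{1+\alpha})$. First, (\ref{eq:lin}) gives $Y(s+T)\le\mathcal Sg+C_1Q$. Next, take $z(s)=(g+Jg^{1+\alpha})/K$. Then $z(s)\le D(s)$ by (\ref{eq:ind}), and $z(s)\le(1+J)g/K$. The comparison principle and (\ref{eq:lin}) yield
$$KD(s+T)\geq Kz(s+T)\geq\mathcal Sg+Je^{-\Lambda T}Q-C_1K^{-\alpha}(1+J)^{1+\alpha}Q.$$
If $K^\alpha\geq C_1(1+J)^{1+\alpha}$, we obtain
$$KD(s+T)\geq Y(s+T)+Q.$$
This proves (\ref{eq:ind}) at time $s+T$ at every point $x$ such that $Q(x)\geq JY(s+T,x)^{1+\alpha}$.

\smallskip

\noindent 3. {\em The other points.} Suppose that $Q(x)<JY(s+T,x)^{1+\alpha}$. By H\"older's inequality,
$$\int_{|y-x|\geq R}k_T(x,y)g(y)\,dy\le J^{\frac1{1+\alpha}}\,Y(s+T,x)\Big(\int_{|y-x|\geq R}k_T(x,y)\,dy\Big)^{\frac\alpha{1+\alpha}}.$$
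For some $R$ which does not depend on $s$, $x$ or $K$, this is at most $\frac12e^{-\Lambda T}Y(s+T,x)$. As $Y(s+T)\le e^{\Lambda T}P_Tg$, it follows that
$$Y(s+T,x)\le2e^{\Lambda T}\sup_{B_R(x)}g\le C_2\int_{s+1}^{s+2}p(t,x)\,dt\le C_2D(s+T,x).$$
Here we have used (\ref{eq:YD}) and the Harnack inequality, and $C_2$ does not depend on $s$, $x$ or $K$. Hence (\ref{eq:ind}) also holds at $(s+T,x)$, provided that $K\geq(1+J)C_2$.
\end{pf}

\noindent{\bf Proof of Proposition \ref{prop:late}.} Apply Lemma \ref{lem:key} with $h=|a|/8$. Using the Harnack inequality at both ends, we get
$$p(t-3h,x)\le C\int_{t-2h}^{t-h}p(s,x)\,ds\le C(v-\uU)(t,x)\le C\int_{t-H-1}^{t-8h}p(s,x)\,ds\le Cp(t-4h,x).$$
Since $t-4h=t+a/2$, Lemma \ref{lem:back} concludes the proof.\hfill$\Box$

\section{The general case: proof of Theorem \ref{th:main}}\label{sec:main}

By (\ref{eq:sandwich}), for $t\geq H+1$ there is a unique $\tau(t,x)\in[-H,0]$ such that
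$$v(t,x)=U(t+\tau(t,x),x).$$

\begin{prop}\label{prop:lag}
For all $\e\in(0,1/2)$, $\tau(t,x)$ has a limit as $t\to+\infty$ with $(t,x)\in\cT_\e$.
\end{prop}

We argue by contradiction. Assume that, for some $\e$, there exist $a\in\R$ and $\rho\in(0,1/2]$ such that both sets
$$Z^\pm:=\{(t,x)\in\cT_\e\ :\ \pm(\tau(t,x)-a)\geq5\rho\}$$
contain points with arbitrarily large times. Note that $-H+5\rho\le a\le-5\rho$. The numbers $\e$, $a$ and $\rho$ are fixed until the end of Section \ref{sec:contra}.

\subsection{Sub- and super-solutions}

We use barriers of the type introduced by Fife and McLeod \cite{FM}, with shifts in time as in \cite{MNRR,Z13}. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $(-\infty,1/4]$ and $\zeta=1$ on $[1/2,+\infty)$. For $t\geq2H+3$, $\sigma\in[-1,H+1]$ and $r\geq0$, define
$$F^\pm(\sigma,r)(t,x):=\pm\big(v(t,x)-V\big)-r\zeta(V),\qquad V=U(t+a\pm\sigma,x).$$
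For $m\in[0,H+1]$ and $b>0$, define
$$W^\pm_{m,b}:=F^\pm\big(m-Mr(t),r(t)\big),\qquad r(t)=be^{-\beta t},$$
where $M$ is fixed by the next lemma.

\begin{lem}\label{lem:FM}
If $M\geq1$ is large enough, then for $0\le r\le1/M$,
\begin{equation}\label{eq:monoF}
\tfrac12\,p(t+a\pm\sigma,x)\le-\partial_\sigma F^\pm\le\tfrac32\,p(t+a\pm\sigma,x),\qquad\partial_rF^\pm\le0.
\end{equation}
Moreover, $W^\pm_{m,b}$ satisfies the hypotheses of Lemma \ref{lem:path} on every compact interval of times $t\geq 2H+3$ on which $Mr(t)\le1$.
\end{lem}
\begin{pf}
Take $M\geq2\max(\|\zeta'\|_\infty,1/\delta)$. Then (\ref{eq:monoF}) follows from $-\partial_\sigma F^\pm=(1\pm r\zeta')p$. Now let $\sigma=m-Mr(t)$ and $\overline V:=V\pm r(t)\zeta(V)$, so that $W^\pm_{m,b}=\pm(v-\overline V)$. With $\zeta$ evaluated at $V$ and $p$ at $(t+a\pm\sigma,x)$, one computes
\begin{align*}
\pm\frac1r\big(\partial_t\overline V-\cL\overline V-f(x,\overline V)\big)
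={}&(1\pm r\zeta')M\beta p+\zeta'f(x,V)-\zeta''A\nabla V\cdot\nabla V\\
&-\beta\zeta\mp\frac{f(x,\overline V)-f(x,V)}r.
\end{align*}
Where $V\le1/4$, the right-hand side equals $M\beta p>0$. Where $V\geq1-\delta/2$, it is at least $\beta_0-\beta\geq0$. Elsewhere, Lemma \ref{lem:behind} bounds it from below by $cM-C$, with $c$ and $C$ independent of $M$. For large $M$ it is thus nonnegative, which gives $\partial_tW^\pm_{m,b}-\cL W^\pm_{m,b}\le\Lambda|W^\pm_{m,b}|$. The conormal condition and the decay at infinity are inherited from $U$ and $v$.
\end{pf}

Take $t_*\geq2H+3$ with $Me^{-\beta t_*}\le\rho$, and define the early and late sets
$$E^\pm:=\{(t,x)\ :\ t\geq t_*,\ W^\pm_{2\rho,1}(t,x)>0\}.$$

\begin{lem}\label{lem:E}
The following properties hold.
\begin{enumerate}
\item $\pm(\tau-a)>\rho$ on $E^\pm$.
\item For all $X\geq0$, the sets $E^\pm\cap\{0\le x_1\le X\}$ are bounded.
\item If $0\le m\le4\rho$ and $b>0$, then $W^\pm_{m,b}>0$ at all points of $Z^\pm$ with large enough time. In particular, the points of $Z^\pm$ with large enough time belong to $E^\pm$.
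\item For all $S\geq t_*$, the set $E^-\cap\{t=S\}$ is bounded.
\end{enumerate}
\end{lem}
\begin{pf}
Part 1 holds because $2\rho-Me^{-\beta t}\geq\rho$. For $0\le x_1\le X$ and large $t$, Lemma \ref{lem:behind} and (\ref{eq:sandwich}) give $\zeta(V)=1$ and $|v-V|\le Ce^{-2\beta t}<e^{-\beta t}$. This is part 2. On $Z^\pm$, (\ref{eq:near}) gives $W^\pm_{m,b}\geq c\rho-be^{-\beta t}$ for large $t$, which is part 3. Lastly, by (\ref{eq:comp}) and since $v(|a|/2)\geq cU_0$,
$$U(S+a)\le C(S)P_{S+a}U_0,\qquad v(S)\geq c(S)P_{S+a/2}U_0.$$
By Lemma \ref{lem:tail}, $U(S+a,x)/v(S,x)\to0$ as $|x_1|\to\infty$. Together with part 1, this proves part 4.
\end{pf}

By part 2, we can increase $t_*$ so that $E^+$ and $E^-$ do not meet $\{x_1=0\}$.

\subsection{Encounters between early and late points}

For $K\geq1$, we say that $(t,x)$ is {\em $K$-exposed} for the sign $\pm$ if there exist $s\in[1,K]$, $y\in B_K(x)$ and a number $\bar p>0$ such that:
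\begin{itemize}
\item[(a)] $p(t+a\pm\sigma,x)\le K\bar p$ for all $\sigma\in[0,H+1]$;
\item[(b)] for all $y'\in B_{1/K}(y)$, one has $(t-s,y')\notin E^\pm$, and $p(t-s+a\pm\sigma,y')\geq\bar p$ for all $\sigma\in[0,3\rho]$.
\end{itemize}
Proposition \ref{prop:late} only controls the past of late points. For this reason we compare each early point with a point of $E^-$ whose time is larger by
$$\ell:=2H+1.$$

\begin{lem}\label{lem:exposed}
For all $R\geq\ell$, there is $K$ such that a point $(t,x)$ with large $t$ is $K$-exposed for the sign $\pm$ in each of the following cases:
\begin{enumerate}
\item $(t,x)\in E^\pm$, and $(t\pm\ell,\tilde x)\in E^\mp$ for some $\tilde x\in B_R(x)$;
\item there is $(\tilde t,\tilde x)\in Z^\mp$ with $\tilde t\mp\ell\le t\le\tilde t+R$ and $\tilde x\in B_R(x)$.
\end{enumerate}
\end{lem}
\begin{pf}
We start with two observations.

\smallskip

(i) {\em Let $T\geq1$. If $t_1$ is large and $\tau(t_1,y_1)\le a-\rho$, then $\tau(t_1-T,y)\le a$ for some $y$ with $|y-y_1|\le C(T)$.}

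Indeed, set $w:=U(\cdot+a)-v$ and $d:=U(\cdot+a)-U(\cdot-H)$, so that $d\geq\max(w,0)$. Proposition \ref{prop:late} gives
$$w(t_1,y_1)\geq cp(t_1+a,y_1),\qquad d(t_1+|a|/2,y_1)\le Cp(t_1+a,y_1).$$
If $w(t_1-T,\cdot)\le0$ on $B_{R'}(y_1)$, then (\ref{eq:comp}) and (\ref{eq:tail}) give $w(t_1,y_1)\le C\e_{R'}p(t_1+a,y_1)$. This is impossible for large $R'$.

\smallskip

(ii) {\em If $\pm(\tau(t_1,y)-a)\le0$ and $p\asymp\bar p$ on $[t_1-H-1,t_1]\times B_2(y)$, then $\{t_1\}\times B_c(y)$ does not meet $E^\pm$.}

Indeed, $w:=\pm(v-U(\cdot+a))$ satisfies $|w|\le C\bar p$ on $[t_1-1,t_1]\times B_2(y)$, by (\ref{eq:sandwich}). As $w(t_1,y)\le0$, the gradient estimate gives $w(t_1,y')\le C\bar p\,|y'-y|$ on $B_1(y)$. On the other hand, part 1 of Lemma \ref{lem:E} gives $w(t_1,y')\geq c\rho\bar p$ if $y'\in B_1(y)$ and $(t_1,y')\in E^\pm$.

\smallskip

Consider now case 1 with the sign $+$. We apply Proposition \ref{prop:late} at $(t+\ell,\tilde x)$. Since $\ell+a/2\geq H+1$, the values of $p$ are comparable on $[t-H-2,t+H+1]\times B_{R'}(x)$, for any fixed $R'$. By (i), there is $y$ at bounded distance from $x$ with $\tau(t-1,y)\le a$. Using (ii), we obtain (a) and (b) with $s=1$.

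In case 1 with the sign $-$, we apply Proposition \ref{prop:late} at $(t,x)$. The values of $p$ are comparable on $[t-\ell-H-1,t+a/2]\times B_{R+2}(x)$. Using (ii) at $(t-\ell,\tilde x)$, we obtain (a) and (b) with $s=\ell$.

In case 2, $p\asymp1$ on every neighborhood of $(\tilde t,\tilde x)$ of fixed size, by (\ref{eq:near}). For the sign $-$, we use (ii) at $(\tilde t,\tilde x)$. For the sign $+$, we use (ii) at the point with time $\tilde t-\ell-1$ provided by (i).
\end{pf}

We say that $\cG\subset E^\pm$ is {\em backward invariant} if it contains every backward path in $E^\pm$ which starts from one of its points. On such a set, a bound on the lag improves at exposed points.

\begin{lem}\label{lem:gain}
For all $K\geq1$ there is $\eta\in(0,\rho]$ with the following property. Let $\cG\subset E^\pm$ be backward invariant. Let $m\in[4\rho,H+1]$, $b\geq1$ and $t_0\geq t_*$ satisfy $Mbe^{-\beta t_0}\le\rho$ and
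$$W^\pm_{m,b}\le0\quad\hbox{on }\cG\cap\{t\geq t_0\}.$$
Then $W^\pm_{m-\eta,b}\le0$ at every $K$-exposed point of $\cG\cap\{t\geq t_0+K\}$.
\end{lem}
\begin{pf}
Let $(t,x)$ be such a point, and let $s$, $y$, $\bar p$ be as in (a) and (b). The function
$$d:=\pm\big(U(\cdot+a\pm3\rho)-U(\cdot+a\pm2\rho)\big)$$
is a positive linear solution. By (\ref{eq:monoF}), $W^\pm_{m,b}+d/2\le W^\pm_{2\rho,1}$ after time $t_0$. Define
$$\varphi:=\frac{\rho\bar p}2\max\big(1-K|\cdot-y|,0\big),\qquad\psi(t-s+t'):=e^{-\Lambda t'}P_{t'}\varphi\quad(t'\geq0).$$
By (b), $\varphi\le d(t-s)/2$, and thus $\psi\le d/2$ by (\ref{eq:comp}). Hence $z:=W^\pm_{m,b}+\psi$ satisfies $\{z>0\}\subset E^\pm$. Moreover,
$$\partial_tz-\cL z\le\Lambda|W^\pm_{m,b}|-\Lambda\psi\le\Lambda|z|.$$

Suppose that $z(t,x)>0$. Lemma \ref{lem:path} gives a backward path from $(t,x)$ to time $t-s$ in $\{z>0\}$. It lies in $E^\pm$, and therefore in $\cG$. By (b), it ends outside $B_{1/K}(y)$, at a point where $\varphi=0$. At this point of $\cG$ one has $W^\pm_{m,b}=z>0$, a contradiction.

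We conclude that $W^\pm_{m,b}(t,x)\le-\psi(t,x)\le-c(K)\bar p$, by (\ref{eq:gauss}). By (a) and (\ref{eq:monoF}),
$$W^\pm_{m-\eta,b}(t,x)\le\big(\tfrac32K\eta-c(K)\big)\bar p,$$
which is nonpositive for small $\eta$.
\end{pf}

\subsection{Construction of the crossing paths}

The use of crossing paths in this step is inspired by a classical device of planar first-passage percolation; see \cite{ADH}.

For $z\in Z^\pm\cap E^\pm$, let $\cG^\pm(z)$ be the union of the backward paths from $z$ in $E^\pm$. This set is backward invariant and is contained in $\{x_1>0\}$. By Lemma \ref{lem:path}, it contains points at all times between $t_*$ and the time $t(z)$ of $z$. For $S\geq t_*$, define
$$\xi^\pm(S):=\limsup_{z\in Z^\pm,\ t(z)\to+\infty}\ \sup\{x_1\ :\ (S,x)\in\cG^\pm(z)\}\ \in[0,+\infty].$$
By part 4 of Lemma \ref{lem:E}, $\xi^-(S)$ is finite. For each $S$, either $\xi^+(S)\le\xi^-(S+\ell)$ or $\xi^-(S+\ell)\le\xi^+(S)$. Hence, for one of the two signs, there is an unbounded set of times $S$ such that
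\begin{equation}\label{eq:order}
\xi^\pm(S)<+\infty\qquad\hbox{and}\qquad\xi^\pm(S)\le\xi^\mp(S\pm\ell).
\end{equation}
We fix this sign and drop it from $F$, $W$, $E$, $\xi$ and $\cG(z)$.

We choose by induction times $S_k\to+\infty$ which satisfy (\ref{eq:order}), and points $z_k\in Z^\pm\cap E$, such that $S_k<t(z_k)<S_{k+1}$ and
$$\cG(z_k)\cap\{t=S_j\}\subset\{x_1<\xi(S_j)+1\}\quad\hbox{for all }j\le k.$$
This is possible, since the last condition holds as soon as $t(z_k)$ is large. The set
$$\cG:=\bigcup_k\cG(z_k)\subset E\cap\{x_1>0\}$$
is backward invariant. Only the indices $k\geq j$ contribute to it at time $S_j$, so that
\begin{equation}\label{eq:left0}
\cG\cap\{t=S_j\}\subset\{x_1<\xi(S_j)+1\}\quad\hbox{for all }j.
\end{equation}

By (\ref{eq:order}), for each $k$ there is also a point $(\tilde t_k,\tilde x_k)\in Z^\mp$ with $\tilde t_k>S_k+\ell$, and a backward path $\gamma_k$ in $E^\mp$ from this point to time $S_k\pm\ell$, such that $e_1\cdot\gamma_k(S_k\pm\ell)>\xi(S_k)-1$. We define the continuous function
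$$\Gamma_k(t):=2+e_1\cdot\gamma_k\big(\min(t\pm\ell,\tilde t_k)\big),\qquad t\geq S_k.$$
It is equal to $X_k:=2+e_1\cdot\tilde x_k$ for $t\geq\tilde t_k\mp\ell$. By (\ref{eq:left0}),
\begin{equation}\label{eq:left}
\cG\cap\{t=S_k\}\subset\{x_1<\Gamma_k(S_k)\}.
\end{equation}

Since $(\tilde t_k,\tilde x_k)\in\cT_\e$, Lemma \ref{lem:behind} provides $R>\ell+2+\operatorname{diam}\omega$, independent of $k$, with the following property. Set $T_k:=\tilde t_k+R$. Then, for $t\geq T_k$, $x_1=X_k$ and $|s|\le2H+1$,
\begin{equation}\label{eq:wall}
U(t+s,x)\geq\frac12\qquad\hbox{and}\qquad p(t+s,x)\le\frac1{2M}\,e^{-\beta(t-T_k)}.
\end{equation}
Let $K$ be given by Lemma \ref{lem:exposed} for this $R$. For large $k$,
\begin{equation}\label{eq:allexposed}
\hbox{every }(t,x)\in\cG\hbox{ with }S_k\le t\le T_k\hbox{ and }x_1=\Gamma_k(t)\hbox{ is $K$-exposed.}
\end{equation}
Indeed, case 1 of the lemma applies if $t\le\tilde t_k\mp\ell$, with $\tilde x=\gamma_k(t\pm\ell)$, and case 2 applies otherwise. This is where the boundedness of the cross-section is essential. Finally, let $\eta$ be given by Lemma \ref{lem:gain} for this $K$.

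\subsection{Proof of Proposition \ref{prop:lag}}\label{sec:contra}

We call $m\in[3\rho,H+1]$ {\em admissible} if there exist $b\geq1$ and $t_0\geq t_*$ such that
\begin{equation}\label{eq:adm}
W_{m,b}\le0\quad\hbox{on }\cG\cap\{t\geq t_0\}.
\end{equation}
By (\ref{eq:sandwich}), $H+1$ is admissible. No $m\le4\rho$ is admissible, by part 3 of Lemma \ref{lem:E} applied at the points $z_k$. We will reach a contradiction by showing that if $m\geq4\rho$ is admissible, then so is $m-\eta/2$.

Increase $t_0$ in (\ref{eq:adm}) so that $Mbe^{-\beta t_0}\le\rho$. Fix a large $k$ with $S_k\geq t_0+K$.

\smallskip

\noindent 1. We first claim that
\begin{equation}\label{eq:step1}
W_{m-\eta,b}\le0\quad\hbox{on }\cG\cap\{t=T_k,\ x_1\geq X_k\}.
\end{equation}
Otherwise, Lemma \ref{lem:path} gives a backward path in $\{W_{m-\eta,b}>0\}$ from a point of this set to time $S_k$. Since $m-\eta-\rho\geq2\rho$ and $b\geq1$, (\ref{eq:monoF}) shows that $W_{m-\eta,b}\le W_{2\rho,1}$ for $t\geq t_0$. Thus the path lies in $E$, and therefore in $\cG$. It satisfies $x_1\geq\Gamma_k$ at time $T_k$, and $x_1<\Gamma_k$ at time $S_k$ by (\ref{eq:left}). Hence it contains a point with $x_1=\Gamma_k(t)$. By (\ref{eq:allexposed}) and Lemma \ref{lem:gain}, $W_{m-\eta,b}\le0$ at this point, which is a contradiction.

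\smallskip

\noindent 2. We now show that half of this gain is kept for all later times. Set
$$b':=b+\frac\eta{2M}e^{\beta T_k},\qquad W':=W_{m-\eta/2,\,b'}.$$
Write $W_{m,b}=F(\sigma,r)$ and $W'=F(\sigma',r')$. For $t\geq T_k$, one has
$$r'-r=\frac\eta{2M}e^{-\beta(t-T_k)},\qquad\sigma-\sigma'=\frac\eta2\big(1+e^{-\beta(t-T_k)}\big)\in(0,\eta].$$
In particular $Mr'\le2\rho\le1$, so that Lemma \ref{lem:path} applies to $W'$. Also $\sigma'\geq2\rho$, so that $W'\le W_{2\rho,1}$.

At $t=T_k$, one has $\sigma'=\sigma-\eta$ and $r'\geq r$, and thus $W'\le W_{m-\eta,b}$. For $t\geq T_k$ and $x_1=X_k$, (\ref{eq:wall}) shows that $\zeta(V)=1$ in both $W'$ and $W_{m,b}$, and that
$$W'-W_{m,b}\le\frac\eta{2M}e^{-\beta(t-T_k)}-(r'-r)=0.$$
By (\ref{eq:step1}) and (\ref{eq:adm}), it follows that $W'\le0$ at all points of $\cG$ on the parabolic boundary of
$$\mathcal Q:=\{t\geq T_k,\ x_1\geq X_k\},$$
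that is, at those points of $\cG\cap\mathcal Q$ where $t=T_k$ or $x_1=X_k$.

If $W'>0$ at a point of $\cG\cap\mathcal Q$, Lemma \ref{lem:path} gives a backward path in $\{W'>0\}$ from this point to time $T_k$. This path lies in $\cG$ and meets the parabolic boundary of $\mathcal Q$, which is impossible. Hence $W'\le0$ on $\cG\cap\mathcal Q$. By part 2 of Lemma \ref{lem:E}, all points of $\cG$ with large time belong to $\mathcal Q$. Therefore $m-\eta/2$ is admissible, and Proposition \ref{prop:lag} is proved.\hfill$\Box$

\subsection{End of the proof of Theorem \ref{th:main}}

By Lemma \ref{lem:U}, all invading solutions have bounded duration, so the above applies to any pair $u$, $v$. The sets $\cT_\e$ are nested and contain points at all large times. Thus the limit in Proposition \ref{prop:lag} does not depend on $\e$; call it $\tau_v\in[-H,0]$. Since $p$ is bounded, $v(t,x)-U(t+\tau_v,x)\to0$ in $\cT_\e$.

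If $U(t,x)\le\e$, both $v(t,x)$ and $U(t+\tau_v,x)$ lie in $[0,\e]$. If $U(t,x)\geq1-\e$, the Harnack inequality for $1-U$ gives $U(t-H,x)\geq1-C\e$, with $C$ independent of $\e$, and both lie in $[1-C\e,1]$. As $\e$ is arbitrary,
\begin{equation}\label{eq:vU}
\sup_{x_1\geq0}|v(t,x)-U(t+\tau_v,x)|\to0\quad\hbox{as }t\to+\infty.
\end{equation}
The same holds for $u$, with some constant $\tau_u$. This gives (\ref{eq:main}) with $\tau_+=\tau_v-\tau_u$.

Next, $T_v(\theta,x)\to+\infty$ as $x_1\to+\infty$, so that $U(T_v(\theta,x)+\tau_v,x)\to\theta$ by (\ref{eq:vU}). Part 1 of Lemma \ref{lem:behind} yields $T_v(\theta,x)+\tau_v-T_U(\theta,x)\to0$. Subtracting this from the same relation for $u$ gives (\ref{eq:arrival}). The other end of the cylinder is treated by changing $x_1$ into $-x_1$.\hfill$\Box$

\section{The bistable, monostable and periodic cases}\label{sec:appl}

\subsection{Proof of Theorem \ref{th:bist}}

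Let $U$ be given by Lemma \ref{lem:U}, and let $\e\in(0,1/4)$. We have to show that $U$ has bounded duration.

\smallskip

\noindent 1. We claim that there exist $\eta>0$ and $T\geq1$ with the following property: if $t\geq T+2$, $\e\le U(t,x)\le1-\e$ and $p(t,x)\le\eta$, then $p(t-s,x)\le p(t,x)/2$ for some $s\in[1,T]$.

If not, there are points $(t_n,x_n)$ with $t_n\geq n+2$ and $\e\le U(t_n,x_n)\le1-\e$, such that $p_n:=p(t_n,x_n)\to0$ and $p(t_n-s,x_n)>p_n/2$ for all $s\in[1,n]$. We translate by $t_n$ in time and by $e_1\cdot x_n$ in the variable $x_1$. By the Harnack inequality, the translates of $p/p_n$ are locally bounded in $\{t<0\}$. Along a subsequence, the translated coefficients converge, the translated points converge to some $\bar x=(0,\bar x')$, and the translates of $U$ converge in $\{t\le0\}$ to a steady state $\phi$ of a limiting equation. Since $\e\le\phi(\bar x)\le1-\e$, this state is intermediate.

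The translates of $p/p_n$ converge to a solution $\pi\geq0$ of
$$\partial_t\pi=\tilde\cL\pi+\tilde f_u(x,\phi)\pi\quad\hbox{for }t<0,$$
and $\pi(-s,\bar x)\geq1/2$ for all $s\geq1$. Let $\varphi$ be a positive eigenfunction in some $\Omega_R$, with eigenvalue $\lambda>0$. The Harnack inequality gives $\pi(1-s,\cdot)\geq c\varphi$ in $\Omega_R$. Hence $\pi(-1,\bar x)\geq ce^{\lambda(s-2)}\varphi(\bar x)$ for all $s\geq2$, which is absurd.

\smallskip

\noindent 2. Let $|x_1|$ be so large that $U(T+2,x)<\e$. Suppose that $2\e\le U(t_0,x)\le1-\e$ and $p(t_0,x)\le\eta_0$, where $\eta_0\le\eta$. As long as $U(t_j,x)\geq\e$, step 1 provides $t_{j+1}\in[t_j-T,t_j-1]$ with $p(t_{j+1},x)\le2^{-j-1}\eta_0$. Take $h\in(0,1]$ with $h\sup_{t\geq1}p\le\e/2$. By the Harnack inequality,
$$U(t_j-h,x)-U(t_{j+1}-h,x)\le C2^{-j}\eta_0,$$
and therefore $U(t_{j+1},x)\geq3\e/2-2C\eta_0$. If $\eta_0\le\e/(4C)$, the construction never stops. This is impossible, since $T+2\le t_j\le t_0-j$.

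Thus $p\geq c(\e)$ wherever $|x_1|$ is large and $2\e\le U\le1-\e$. This bounds the duration for large $|x_1|$. For bounded $x_1$, it is bounded because $U$ is invading.\hfill$\Box$

\subsection{Proof of Theorem \ref{th:mono}}

Conditions (\ref{hyp:mono}) and (\ref{hyp:q}) pass to limiting equations. For the first assertion, it is thus enough to show that they exclude intermediate steady states. This Liouville property is essentially Lemma 2.3 of \cite{Z13}, and we include a proof. For a function $\phi$, define the flux
$$I_\phi(s):=\int_\omega\big(e_1\cdot A\nabla\phi+q_1\phi\big)(s,x')\,dx'.$$
By (\ref{hyp:q}) and the Poincar\'e inequality in $\omega$,
\begin{equation}\label{eq:flux}
\int_{(s_1,s_2)\times\omega}\cL\phi=I_\phi(s_2)-I_\phi(s_1),\qquad|I_\phi(s)|\le C\|\nabla\phi(s,\cdot)\|_{L^2(\omega)}.
\end{equation}
Let $\phi$ be an intermediate steady state. Its gradient is bounded, so (\ref{eq:flux}) shows that the positive function $f(x,\phi)=-\cL\phi$ is integrable. Applying (\ref{eq:flux}) to $\phi^2$, which satisfies $\cL(\phi^2)=2A\nabla\phi\cdot\nabla\phi-2\phi f(x,\phi)$, we get $\nabla\phi\in L^2(\Omega)$. Hence $I_\phi\to0$ along some sequences which tend to $\pm\infty$. This gives $\int_\Omega f(x,\phi)=0$, a contradiction.

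Assume now that $\inf_xf_u(x,0)>0$. The principal eigenvalue of $-\cL$ in $\Omega_R$ decreases to some $\lambda\geq0$ as $R\to+\infty$. Along a subsequence, the normalized eigenfunctions converge to a positive solution of $-\cL\varphi=\lambda\varphi$ in $\Omega$. By the Harnack inequality and the gradient estimate, $\nabla\ln\varphi$ is bounded. Since $\cL\ln\varphi\le-\lambda$, (\ref{eq:flux}) forces $\lambda=0$.

For large $R$, small multiples of the eigenfunction in $\Omega_R$, extended by $0$, are therefore subsolutions of (\ref{eq:RD}). If $u$ is a nonzero localized solution, one of them lies below $u(1)$. The solution which starts from it increases to a positive steady state, and this state must be $1$. Hence $u$ is invading.\hfill$\Box$

\subsection{Proof of Corollary \ref{cor:per}}

We apply Theorem \ref{th:main} to $u$ and $v(t,x):=u(t,x-Le_1)$. By (\ref{eq:arrival}), $t_{n+1}-t_n\to\tau_+$. Since $u(t,x)\le Ce^{Ct-x_1}$, one has $\tau_+>0$. Set $c^*:=L/\tau_+$.

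Limits $\Phi$ of subsequences of $u(t_n+t,x+nLe_1)$ exist by parabolic estimates. They satisfy $\Phi(0,x_0)=1/2$, and thus $0<\Phi<1$. By (\ref{eq:main}), $\Phi(t+\tau_+,x+Le_1)=\Phi(t,x)$. By (\ref{eq:vU}), $\Phi$ is also a limit of translates of $U$, so that $\partial_t\Phi\geq c(\e)$ wherever $\e<\Phi<1-\e$. Hence $\Phi$ increases from $0$ to $1$ at each point, and locally uniformly by Dini's theorem. It is a pulsating front with speed $c^*$.

Lastly, let $\Psi$ be a pulsating front with speed $c>0$. Then $\Psi(s)\geq U_0$ for some $s$. For large $n$,
$$\frac12=u(t_n,x_0+nLe_1)\le\Psi(t_n+s,x_0+nLe_1)=\Psi(t_n+s-nL/c,x_0).$$
Therefore $t_n-nL/c$ is bounded from below, which gives $c\geq c^*$.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Ar} D.G. Aronson.
\newblock Non-negative solutions of linear parabolic equations.
\newblock {\em Ann. Scuola Norm. Sup. Pisa}, 22:607--694, 1968.

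\bibitem{ADH} A. Auffinger, M. Damron, and J. Hanson.
\newblock Limiting geodesics for first-passage percolation on subsets of $\mathbb{Z}^2$.
\newblock {\em Ann. Appl. Probab.}, 25:373--405, 2015.

\bibitem{BH} H. Berestycki and F. Hamel.
\newblock Generalized transition waves and their properties.
\newblock {\em Comm. Pure Appl. Math.}, 65:592--648, 2012.

\bibitem{BN} H. Berestycki and G. Nadin.
\newblock Asymptotic spreading for general heterogeneous Fisher-KPP type equations.
\newblock {\em Mem. Amer. Math. Soc.}, 280, 2022.

\bibitem{Br} M. Bramson.
\newblock Convergence of solutions of the Kolmogorov equation to travelling waves.
\newblock {\em Mem. Amer. Math. Soc.}, 44, 1983.

\bibitem{CDS} J. \v Cern\'y, A. Drewitz, and L. Schmitz.
\newblock (Un-)bounded transition fronts for the parabolic Anderson model and the randomized F-KPP equation.
\newblock arXiv:2102.01049.

\bibitem{DHH} A. Drewitz, P. Hanigk, and L. Hartung.
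\newblock Sublinear power-law growth of level set diameters in heterogeneous F-KPP equations.
\newblock arXiv:2611.03332.

\bibitem{DGM} A. Ducrot, T. Giletti, and H. Matano.
\newblock Existence and convergence to a propagating terrace in one-dimensional reaction-diffusion equations.
\newblock {\em Trans. Amer. Math. Soc.}, 366:5541--5566, 2014.

\bibitem{FZ} J. Fang and X.-Q. Zhao.
\newblock Bistable traveling waves for monotone semiflows with applications.
\newblock {\em J. Eur. Math. Soc.}, 17:2243--2288, 2015.

\bibitem{FM} P.C. Fife and J.B. McLeod.
\newblock The approach of solutions of nonlinear diffusion equations to travelling front solutions.
\newblock {\em Arch. Ration. Mech. Anal.}, 65:335--361, 1977.

\bibitem{GGN} J. Garnier, T. Giletti, and G. Nadin.
\newblock Maximal and minimal spreading speeds for reaction diffusion equations in nonperiodic slowly varying media.
\newblock {\em J. Dynam. Differential Equations}, 24:521--538, 2012.

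\bibitem{Gi} T. Giletti.
\newblock Convergence to pulsating traveling waves with minimal speed in some KPP heterogeneous problems.
\newblock arXiv:1304.0832.

\bibitem{HN} F. Hamel and G. Nadin.
\newblock Diameters of the level sets for reaction-diffusion equations in nonperiodic slowly varying media.
\newblock arXiv:2105.08359.

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, and L. Ryzhik.
\newblock The logarithmic delay of KPP fronts in a periodic medium.
\newblock {\em J. Eur. Math. Soc.}, 18:465--505, 2016.

\bibitem{KPP} A.N. Kolmogorov, I.G. Petrovskii, and N.S. Piskunov.
\newblock \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique.
\newblock {\em Bull. Univ. \'Etat Moscou, S\'er. Internat. A}, 1:1--26, 1937.

\bibitem{Li} G.M. Lieberman.
\newblock {\em Second Order Parabolic Differential Equations}.
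\newblock World Scientific, 1996.

\bibitem{Ma} H. Matano.
\newblock Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation.
\newblock {\em J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 29:401--441, 1982.

\bibitem{MNRR} A. Mellet, J. Nolen, J.-M. Roquejoffre, and L. Ryzhik.
\newblock Stability of generalized transition fronts.
\newblock {\em Comm. Partial Differential Equations}, 34:521--552, 2009.

\bibitem{Na} G. Nadin.
\newblock Critical travelling waves for general heterogeneous one-dimensional reaction-diffusion equations.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 32:841--873, 2015.

\bibitem{NRRZ} J. Nolen, J.-M. Roquejoffre, L. Ryzhik, and A. Zlato\v s.
\newblock Existence and non-existence of Fisher-KPP transition fronts.
\newblock {\em Arch. Ration. Mech. Anal.}, 203:217--246, 2012.

\bibitem{Ro} J.-M. Roquejoffre.
\newblock Eventual monotonicity and convergence to travelling fronts for the solutions of parabolic equations in cylinders.
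\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 14:499--552, 1997.

\bibitem{Z13} A. Zlato\v s.
\newblock Generalized traveling waves in disordered media: existence, uniqueness, and stability.
\newblock {\em Arch. Ration. Mech. Anal.}, 208:447--480, 2013. arXiv:0901.2369.

\bibitem{Z17} A. Zlato\v s.
\newblock Existence and non-existence of transition fronts for bistable and ignition reactions.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 34:1687--1705, 2017.

\end{thebibliography}
\end{document}
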